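# The $L^1$ concentration problem for band-limited functions, and optimal sets in every $L^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the largest fraction of its $L^1$ norm that a band-limited function can have on a set of given measure, together with all cases of equality. The answer is given by a complex deformation of the prolate spheroidal equation. We also prove that intervals are the only optimal sets in $L^p$ for every $0<p<\infty$, both for band-limited functions and for trigonometric and algebraic polynomials. As a consequence, the smallest subset of $[-1,1]$ that can carry half of the $L^1$ norm of a polynomial of degree $n$ has measure $1-\cos\frac{\pi}{n+2}$.

## 1. Introduction

Let $0<p<\infty$. We consider three spaces $\mathcal V$ of complex functions on a set $X$.

- **Line:** $X=\mathbb R$ and $\mathcal V=B^p_\sigma$, the entire functions of exponential type at most $\sigma$ that lie in $L^p(\mathbb R)$.
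- **Circle:** $X=\mathbb R/2\pi\mathbb Z$ and $\mathcal V=\{P(e^{ix}):\deg P\le n\}$, with $n\ge1$.
- **Segment:** $X=[-1,1]$ and $\mathcal V=\{P(x):\deg P\le n\}$, with $n\ge1$.

For $0<s<|X|$ put
$$
\lambda(s)=\sup\left\{\frac{\int_E|f|^p}{\int_X|f|^p}:\ 0\ne f\in\mathcal V,\ E\subset X,\ |E|=s\right\}.
$$
A pair $(f,E)$ attaining the supremum is called *extremal*. We identify sets that differ by a null set. For polynomials, $1/(1-\lambda(s))$ is the best constant in the integral Remez inequality $\int_X|f|^p\le C\int_{X\setminus E}|f|^p$.

### Previous results

For $p=2$ on the line, Slepian and Pollak [SP] solved the problem for an interval by means of prolate spheroidal functions. Donoho and Stark [DS] conjectured that intervals are optimal among all sets. Abreu and Speckbacher [AS] recently proved this for $p=2$, on the line and on the circle; see [NRT] for existence and [Z] for stability. For the uniform norm, the sharp inequalities are due to Remez on the segment and to Tikhonov and Yuditskii [TY] on the circle.

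The case $p=1$ governs Logan's phenomenon [Lo, DS]: if $\lambda(s)<\frac12$, then best $L^1$ approximation exactly recovers any $f\in\mathcal V$ from arbitrary integrable noise supported on a set of measure $s$. The following was known.

- On the line, Logan proved $\lambda(s)\le\sigma s/\pi$. Large sieve bounds are in [DL, HL]. The sharp linear bound is $\lambda(s)\le\mathscr C\sigma s/\pi$, where $\mathscr C=0.5409\ldots$ is the Hörmander–Bernhardsson constant, characterized by Bondarenko, Ortega-Cerdà, Radchenko and Seip [BORS].
- Benyamini, Kroó and Pinkus [BKP] studied the threshold $s$ at which $\lambda(s)=\frac12$. Malykhin and Ryutin [MR] showed that it is $\pi/(n+1)$ for trigonometric polynomials of sufficiently large degree $n$, and obtained the analogous result on the line.
- For algebraic polynomials the threshold was known to lie between $1/(n+1)^2$ and $\pi^2/(2(n+2)^2)$; see [BKP, §4.2] and [NT, §2.4].

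To my knowledge, no value of $\lambda$ other than $\frac12$ had been determined on the line for $p=1$, and the optimal sets for general $s$ were unknown for every finite $p\neq2$.

### New results

Fix $c>0$. Call $\mu>0$ *admissible* if, for some $\chi\in\mathbb C$, there is a nonzero $h\in C^2[-1,1]$ with
$$
-\big((1-t^2)h'\big)'+(c^2t^2-2i\mu ct)\,h=\chi h,\qquad h(1)=i\,h(-1). \tag{1}
$$
For $\mu=0$ the differential equation is the prolate spheroidal equation.

**Theorem 1.** *Consider the line with $p=1$, and let $c=\sigma s/4$. There is a smallest admissible number $\mu(c)$, and*
$$
\lambda(s)=\frac1{2\mu(c)} .
$$
*For $\mu=\mu(c)$, the number $\chi$ in (1) is unique and real, and $h$ is unique up to a constant factor. Put $\Phi(z)=\int_{-1}^1h(t)e^{iczt}\,dt$. The extremal pairs are exactly*
$$
E=[x_0-\tfrac s2,\,x_0+\tfrac s2],\qquad f(x_0+\tfrac s2z)=C\,\Phi(z)\Phi(-z),\qquad x_0\in\mathbb R,\ C\ne0 .
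$$

**Theorem 2.** *Let $0<p<\infty$. In all three settings extremal pairs exist. In every extremal pair, $f$ has only real zeros and $E$ is an interval (an arc, on the circle). On the segment, $E=[-1,-1+s]$ or $E=[1-s,1]$.*

**Corollary 3.** *For every $n\ge1$, the least measure of a set carrying half of the $L^1$ norm of a nonzero polynomial of degree at most $n$ is*

*(a) $1-\cos\frac\pi{n+2}$ for algebraic polynomials on $[-1,1]$;*

*(b) $\frac{\pi}{n+1}$ for trigonometric polynomials.*

**Corollary 4.** *If $\mu(c)=m$ is an integer, then $e^{-ict}h(t)$ is a polynomial of degree less than $m$, so the extremal function is elementary. The least measure of a set carrying a quarter of the norm of a nonzero $f\in B^1_\sigma$ is $2d/\sigma$, where $d=0.739085\ldots$ is the real root of $\cos d=d$.*

### Method

The proof of Theorem 1 uses the idea of Gorbachev's paper [G] on the Nikolskii constant, which builds on [BORS] and on Geronimus [Ge]. One distributes the zeros of an $L^1$ extremal function alternately between two factors. The logarithm of their quotient is then the analytic completion of the sign of the function. Extremality produces a spectral gap, the gap forces a Wronskian identity, and that identity gives a linear differential equation.

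In our problem the function with a spectral gap has two additional jumps, of height $1/\lambda$. This is how the unknown constant becomes a coefficient of the equation. A positivity argument (Section 4) then selects the correct solution, with no numerical verification.

For Theorem 2 we take two ideas from [AS]: translating a block of zeros, and passing from the circle to the line. The proof in [AS] uses the quadratic structure of $p=2$. We replace that structure by a maximum principle in the position of a zero, and by a rigid translation of one component of $X\setminus E$.

### Standard facts

We use the following properties of a nonzero $f\in B_\sigma^p$; see [B, Chapters 2, 6, 11]. The function is bounded on $\mathbb R$ and tends to $0$ there. It has $O(1+r)$ zeros in $|z|\le r$. The Plancherel–Pólya theorem, with subharmonicity and Cauchy's estimate, gives
$$
\sum_{k\in\mathbb Z}M_k<\infty,\qquad M_k=\sup_{|x-k|\le2}|f'(x)|^p. \tag{2}
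$$
Schwartz functions are dense in $B^p_\sigma$: use $f((1-\varepsilon)x)\eta(\varepsilon x)$, where $\eta$ is a Schwartz function of type at most $\sigma$ with $\eta(0)=1$.

## 2. Proof of Theorem 2

In Steps 1–5, $(f,E)$ is an extremal pair. Write $\lambda=\lambda(s)\in(0,1)$, $F=|f|^p$ and $w=1_E-\lambda$. Then $\int_XwF=0$, and
$$
\int_X(1_{E'}-\lambda)|g|^p\le0\qquad(g\in\mathcal V,\ |E'|=s). \tag{3}
$$

### Step 1. The set $E$ is a superlevel set

The function $F$ is not constant. On the line this is clear. In the other cases a constant $F$ gives the ratio $s/|X|$, and a function of nonconstant modulus does strictly better on its superlevel set.

Since $|f|^2$ is real analytic, the positive level sets of $F$ are finite. As $E$ maximizes $\int_EF$ among sets of measure $s$, we have
$$
E=\{F>\gamma\}\quad\text{for some }\gamma>0 .
$$
Thus $E$ is a finite union of intervals. We call the components of $X\setminus E$ *gaps*.

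### Step 2. The zeros are real

On the line and the segment, put $\zeta(x)=x$, let $\Omega$ be the upper half-plane, and put $\delta(a)=\operatorname{Im}a$. On the circle, put $\zeta(x)=e^{ix}$, let $\Omega$ be the unit disc, and put $\delta(a)=1-|a|^2$.

Suppose that $f$ has a nonreal zero, or, on the circle, that $\deg P<n$. Reflecting the zero if necessary, we can write $|f|=|\zeta-a_0|\,|g|$ on $X$, where $a_0\in\Omega$ and $(\zeta-a)g\in\mathcal V$ for all $a\in\mathbb C$. (If $\deg P<n$ on the circle, take $a_0=0$.) The continuous function
$$
\Theta(a)=\int_Xw\,|\zeta-a|^p|g|^p
$$
is nonpositive by (3), and it vanishes at $a_0$.

The function $K=\delta^{-p/2}\Theta$ is a superposition of Poisson kernels raised to the power $-p/2$. Hence $\Delta_{\rm hyp}K=\frac p2(\frac p2+1)K$ in $\Omega$, where $\Delta_{\rm hyp}$ is the hyperbolic Laplacian. By the strong maximum principle, a nonpositive solution with an interior zero vanishes identically. So $\Theta=0$ on $\overline\Omega$.

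Take $a=\zeta(x_0)$ with $x_0$ interior to $E$. Then $((\zeta-a)g,E)$ is extremal and its function vanishes at $x_0$. This contradicts Step 1.

Let $\theta_j$ be the distinct zeros of $f$, with multiplicities $m_j$. There is at least one, since $f$ is neither a constant nor an exponential. Put $k_j(x)=1/(x-\theta_j)$, or $k_j(x)=\frac12\cot\frac{x-\theta_j}2$ on the circle. Factorization (Hadamard's, on the line) gives
$$
(\log F)''=p\sum_jm_jk_j'<0\quad\text{away from the zeros.} \tag{4}
$$

### Step 3. First variations

Move the zero $\theta_j$ with its full multiplicity, keeping $E$ fixed. The integral in (3) is a $C^1$ function of its position, because $|x|^{pm_j}$ is locally absolutely continuous. Therefore
$$
\int_XwF=0,\qquad\int_XwFk_j=0\quad\text{for all }j. \tag{5}
$$

Let $Z$ be a finite set of zeros. Put $F_1=\prod_{\theta_j\in Z}|\zeta-\zeta(\theta_j)|^{pm_j}$, $F_2=F/F_1$, and $u_i=\log F_i$. We claim that
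$$
\int_XwF_1'F_2'=\int_XwF\,u_1'u_2'=0. \tag{6}
$$
For polynomials this follows from (5), since for $j\ne l$ the product $k_jk_l$ is a linear combination of $1,k_j,k_l$.

On the line, for $\theta_j\in Z$, Hadamard's factorization gives
$$
k_ju_2'=u_2'(\theta_j)\,k_j+p\sum_{\theta_l\notin Z}\frac{m_l\,k_l}{\theta_l-\theta_j}.
$$
So (6), with absolute convergence, follows from (5) once we know that
$$
\sum_l\frac{m_l}{1+|\theta_l|}\int_{\mathbb R}\frac{F(x)}{|x-\theta_l|}\,dx<\infty .
$$

The part of the integral with $|x-\theta_l|\le1$ is at most $2M_k/p$, where $k=\lfloor\theta_l\rfloor$. There are $O(1+|k|)$ zeros with a given $k$, so (2) controls these parts.

For the remaining parts, it suffices that $\sum_{|x-\theta_l|>1}m_l(1+|\theta_l|)^{-1}|x-\theta_l|^{-1}$ be bounded in $x$. The $O(1+|x|)$ zeros with $|\theta_l|\le2|x|$ contribute $O(1/(1+|x|))$ each. The others contribute $O((1+|\theta_l|)^{-2})$ each. This proves (6).

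### Step 4. The set $E$ is connected

Suppose not. Then some gap $G=[a,b]$ lies between two components of $E$, and $F(a)=F(b)=\gamma$. By (4), every such gap contains a zero in its interior. Let $Z$ be the set of zeros in $G$.

Translate $G$ and $Z$ together by a small amount $\tau$. The set $E_\tau=(E\cup G)\setminus(G+\tau)$ has measure $s$. By (3),
$$
H(\tau):=\int_X(1_{E_\tau}-\lambda)\,F_1(x-\tau)F_2(x)\,dx\le0=H(0).
$$
Choose $J=[a',b']$ with $a'<a$ and $b'>b$ interior to the adjacent components of $E$. Then
$$
H(\tau)=\int_{X\setminus J}w(x)F_1(x-\tau)F_2(x)\,dx+\int_{a'-\tau}^{b'-\tau}w(x)F_1(x)F_2(x+\tau)\,dx .
$$
In each integral the translated factor is smooth. Off $J$, the first two derivatives of $F_1(x-\tau)$ are $O(F_1(x))$. Also $wF_1$ is smooth near $a'$ and $b'$. Hence $H$ is $C^2$ near $0$.

Write $[g]_J$ for the increment of $g$ over an interval $J$. Differentiation gives
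$$
H''(0)=\int_{X\setminus J}wF_1''F_2+\int_JwF_1F_2''+(1-\lambda)\,[F_1'F_2-F_1F_2']_J .
$$
Adding (6) changes the two integrands into $w(Fu_1')'$ and $w(Fu_2')'$. Since $w=(1-\lambda)-1_{X\setminus E}$, we can integrate explicitly. The terms at $a'$ and $b'$ cancel, leaving
$$
H''(0)=-[Fu_2']_G-\sum_{G'\ne G}[Fu_1']_{G'}+(1-\lambda)[Fu_1']_X. \tag{7}
$$
Here $G'$ runs over the other gaps, and values at $\pm\infty$ are $0$. The last term vanishes on the line and on the circle.

The first term is $\gamma(u_2'(a)-u_2'(b))\ge0$, since $u_2$ is concave on $G$. The function $u_1'$ is strictly decreasing on each component of $X\setminus G$.

On the circle there is another gap, and each such gap $G'=[\alpha,\beta]$ contributes $\gamma(u_1'(\alpha)-u_1'(\beta))>0$.

On the line or the segment, let $G'$ have endpoints $\alpha\le\beta$ and lie to the right of $G$. Then $F(\beta)\le F(\alpha)=\gamma$ and $0\le u_1'(\beta)\le u_1'(\alpha)$. So its contribution is nonnegative, and is positive if $\alpha<\beta$. Gaps on the left are symmetric. On the line, the unbounded gaps therefore contribute positively. On the segment,
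$$
[Fu_1']_X=F(1)u_1'(1)+F(-1)|u_1'(-1)|\ge0 .
$$
This is positive unless $F(1)=0$, and in that case $1$ belongs to a gap of positive length.

In every case $H''(0)>0$, a contradiction.

### Step 5. On the segment, $E$ reaches an endpoint

Suppose $E=(\alpha,\beta)$ with $-1<\alpha<\beta<1$. The polynomial $f$ has a real zero $\theta\notin[\alpha,\beta]$. By symmetry assume $\theta<\alpha$.

Let $x_0\in(\alpha,\beta)$ be the fixed point of the increasing affine map of $[-1,1]$ onto $[\alpha,\beta]$. Then $E$ occupies the proportion $s/2$ of both $[-1,x_0]$ and $[x_0,1]$. By affine invariance,
$$
\int_{-1}^{x_0}wF\le0,\qquad\int_{x_0}^1wF\le0 .
$$
The sum is zero, so both integrals vanish. Thus $(f,(x_0,\beta))$ is extremal on $[x_0,1]$. Applying (5) on that segment gives
$$
\int_{x_0}^1w(x)F(x)\Big(\frac1{x-\theta}-\frac1{\beta-\theta}\Big)dx=0 .
$$
But the integrand is positive almost everywhere, a contradiction.

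### Step 6. Existence

For polynomials, existence follows from compactness, since $f\mapsto\max_{|E|=s}\int_E|f|^p$ is continuous.

For the line, let $\lambda_n$ be the corresponding constant for sets of measure $s$ and trigonometric polynomials of period $2\pi n/\sigma$ with frequencies in $[-\sigma,\sigma]$. Up to scaling and a unimodular factor, this is the circle problem of degree $2n$. So $\lambda_n$ is attained on $[-s/2,s/2]$ by some $T_n$, which we normalize by $\int|T_n|^p=1$ over a period.

If $f\in B^p_\sigma$ is a Schwartz function, its periodization is such a trigonometric polynomial. On $|x|\le\pi n/\sigma$ it differs from $f$ by $O(n^{-k})$ for every $k$. By density, $\lambda(s)\le\liminf\lambda_n$.

Bernstein's inequality shows that $|T_n|\ge\frac12\|T_n\|_\infty$ on an interval of length $1/\sigma$. Hence $|T_n(z)|\le Ce^{\sigma|\operatorname{Im}z|}$ uniformly in $n$. A subsequence converges locally uniformly to a function $T$ of type at most $\sigma$ with
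$$
\int_{\mathbb R}|T|^p\le1,\qquad \int_{-s/2}^{s/2}|T|^p\ge\lambda(s).
$$
This gives an extremal pair. ∎

Since the supremum is attained, $\lambda(s)$ is strictly increasing. Passing to the best subset of a given measure shows that $\lambda(s)/s$ is nonincreasing. In particular, $\lambda$ is continuous.

### Proof of Corollary 3

(a) Let $x_1=\cos\frac\pi{n+2}$ and $I=[x_1,1]$. Let $\omega=\operatorname{sgn}U_{n+1}$, where $U_{n+1}$ is the Chebyshev polynomial of the second kind. Then $\omega=1$ almost everywhere on $I$, and it is classical that $\omega$ is orthogonal to all polynomials of degree at most $n$.

By Theorem 2 and Step 1, $\lambda(|I|)$ is attained on $I$ by a real polynomial $P$ that is positive on $I$. Therefore
$$
\int_I|P|=-\int_{X\setminus I}\omega P\le\int_{X\setminus I}|P| .
$$
Equality holds for $P=U_{n+1}(x)/(x-x_1)$. So $\lambda(|I|)=\frac12$, and strict monotonicity finishes the proof.

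(b) Use the circle problem of degree $2n$. By Step 2, an extremal trigonometric polynomial has $2n$ real zeros, so it is a multiple of a real one. Repeat the argument with $x_1=\frac\pi{2n+2}$, $I=[-x_1,x_1]$ and $\omega=\operatorname{sgn}\cos((n+1)x)$. Equality holds for $\cos((n+1)x)/(\cos x-\cos x_1)$. ∎

## 3. The differential equation

From now on $p=1$ and $X=\mathbb R$. By scaling and Theorem 2 we may take $s=2$, $\sigma=2c$ and $E=I=[-1,1]$. Put $\mu=1/(2\lambda)>\frac12$. In this section we show that $\mu$ is admissible. We write $z=x+iy$ and $f^\#(z)=\overline{f(\bar z)}$.

### 3.1. The extremal function

**Lemma 5.** *Up to a constant factor there is exactly one extremal function for $I$. It has type exactly $2c$ and the form*
$$
\varphi(z)=\prod_{k\ge1}\Big(1-\frac{z^2}{\tau_k^2}\Big),\qquad1<\tau_1<\tau_2<\cdots,\qquad\tau_k\ge k/C .
$$
*The function $\psi=\operatorname{sgn}\varphi-2\mu1_I$ satisfies*
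$$
\int_{\mathbb R}g\psi=0\qquad(g\in B^1_{2c}). \tag{8}
$$

*Proof.* By Step 1, an extremal function $f$ has no zeros in $I$. Put $f_\theta=\frac12(e^{i\theta}f+e^{-i\theta}f^\#)$. On $\mathbb R$ we have $|f|=\frac14\int_0^{2\pi}|f_\theta|\,d\theta$. By (3) and continuity in $\theta$, each $f_\theta$ is extremal or identically zero. Choosing $\theta$ with $f_\theta(0)=0$ gives $f_\theta\equiv0$. So $f$ is a multiple of a real function $\varphi$ with $\varphi(0)=1$, and $\varphi>0$ on $I$.

Differentiating $\int w|\varphi+\varepsilon g|$ at $\varepsilon=0$ gives (8) for real $g$, and hence for all $g$.

The zeros of $\varphi$ are real by Theorem 2. If $\theta$ were a multiple zero, then $g(x)=(x^2-1)\varphi(x)/(x-\theta)^2$ would lie in $B^1_{2c}$ and satisfy $g\psi>0$ almost everywhere. This contradicts (8), so the zeros are simple.

Let $\varphi_1$ be another real extremal function with $\varphi_1(0)=1$. By (8),
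$$
\int\varphi_1\operatorname{sgn}\varphi=2\mu\int_I\varphi_1=\int|\varphi_1| .
$$
So $\varphi_1$ and $\varphi$ have the same signs and the same simple zeros. Thus $\varphi_1=e^{az}\varphi$ with $a$ real. A nonzero function of exponential type that is bounded on $\mathbb R$ cannot decay exponentially on a half-line, so $a=0$.

In particular $\varphi$ is even, and Hadamard's theorem gives the product. If the type were less than $2c$, then $\varphi(rz)$ with $r$ slightly larger than $1$ would have a larger concentration on $I$. ∎

### 3.2. The alternating factorization

As in [BORS, G], put
$$
\Phi(z)=\prod_{k\ge1}\Big(1+(-1)^k\frac z{\tau_k}\Big),\qquad\Psi(z)=\Phi(-z).
$$
The product converges locally uniformly, because $\sum(-1)^k/\tau_k$ and $\sum\tau_k^{-2}$ converge. We have $\varphi=\Phi\Psi$, and the two factors have no common zero.

For $y>0$ define
$$
S(z)=z\int_{\mathbb R}\frac{\operatorname{sgn}\varphi(\xi)}{\xi^2-z^2}\,d\xi,\qquad
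\ell(z)=z\int_{-1}^1\frac{d\xi}{\xi^2-z^2}=\log\frac{z-1}{z+1}.
$$
Since $\varphi$ is even, $\operatorname{Im}S/\pi$ is the Poisson integral of $\operatorname{sgn}\varphi$, and $S'(z)=\int\operatorname{sgn}\varphi(\xi)\,(\xi-z)^{-2}d\xi$. Thus $|\operatorname{Im}S|<\pi$ and $|S'|\le\pi/y$.

The series $\operatorname{sgn}\varphi=1+2\sum_k(-1)^k1_{\{|\xi|>\tau_k\}}$ has bounded partial sums. Termwise integration gives
$$
S(z)=i\pi+2\sum_k(-1)^k\big(\log(1+z/\tau_k)-\log(1-z/\tau_k)\big).
$$
Consequently
$$
N:=e^{S/2}=i\,\Phi/\Psi,\qquad\operatorname{Re}N>0\quad(y>0). \tag{9}
$$

Apply (8) to $g(\xi)=(\varphi(\xi)-\varphi(z))/(\xi^2-z^2)$. Since $\psi\varphi$ is even, we obtain
$$
\varphi(z)\big(S(z)-2\mu\ell(z)\big)=M(z):=\int_{\mathbb R}\frac{\psi(\xi)\varphi(\xi)}{\xi-z}\,d\xi. \tag{10}
$$
As $y\to\infty$, both $M(iy)$ and $\ell(iy)$ tend to $0$, while $\varphi(iy)\ge1$. Hence
$$
N(iy)\to1. \tag{11}
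$$

### 3.3. The Wronskian identity

For $R=|z|\ge1$ and $y\ne0$, write $\kappa=R/|y|$.

**Lemma 6.** *Let $d,m\ge0$ be integers. An entire function $G$ with $|G(z)|\le CR^d\kappa^m$ for all such $z$ is a polynomial of degree at most $d$.*

*Proof.* On $|z|=R$ we have $|1-z^2/R^2|=2/\kappa$. The maximum principle for $(1-z^2/R^2)^mG(z)$ gives $|G|\le C'R^d$ on $|z|\le R/2$. ∎

Let $L=\Phi'/\Phi$. By (9), $L=\varphi'/(2\varphi)+S'/4$. We have $|z\pm\tau_k|\ge(R+\tau_k)/(2\kappa)$ and $\sum_k(R+\tau_k)^{-2}\le C/R$. Using the partial fraction series for $\varphi'/\varphi$ and $L'$, and the integrability of $\psi\varphi$, we get for $y>0$
$$
|\varphi'/\varphi|+|L|\le C\kappa^2,\qquad|L'|\le\frac{C\kappa^2}R,\qquad|M|\le\frac{C\kappa}R,\qquad|M'|\le\frac{C\kappa^2}{R^2}. \tag{12}
$$

Consider the even real entire function
$$
W=(z^2-1)(\Phi'\Psi-\Phi\Psi')-2\mu\,\Phi\Psi .
$$
Since $\ell'=2/(z^2-1)$, equations (9) and (10) give
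$$
W=\tfrac12(z^2-1)\,\varphi\,(S-2\mu\ell)'=\tfrac12(z^2-1)\big(M'-M\varphi'/\varphi\big).
$$
So $|W|\le CR\kappa^3$ in the upper half-plane, and by symmetry in the lower one. By Lemma 6, $W$ has degree at most $1$. Being even, **$W$ is constant.**

Direct differentiation gives
$$
W'=\Psi\big[((z^2-1)\Phi')'-2\mu\Phi'\big]-\Phi\big[((z^2-1)\Psi')'+2\mu\Psi'\big]. \tag{13}
$$
The second bracket is the first one evaluated at $-z$. Since $W'=0$ and $\Phi,\Psi$ have no common zeros, the function
$$
Q=-\frac{((z^2-1)\Phi')'-2\mu\Phi'}{\Phi}=-(z^2-1)(L'+L^2)-(2z-2\mu)L
$$
is entire, even and real. By (12), $|Q|\le CR^2\kappa^4$. Lemma 6 gives $Q=qz^2-\chi$ with $q,\chi$ real.

To find $q$, put $\rho(y)=\frac d{dy}\log\varphi(iy)\ge0$. Then $L(iy)=-\frac i2\rho(y)+O(1/y)$, so (12) gives $q=\lim_{y\to\infty}\rho(y)^2/4$. Now $\varphi(iy)$ is the maximum of $|\varphi|$ on $|z|=y$, so $\lim\rho$ is the type $2c$. Thus $q=c^2$, and
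$$
\mathcal D_\mu\Phi:=\big((z^2-1)\Phi'\big)'-2\mu\Phi'+c^2z^2\Phi=\chi\Phi. \tag{14}
$$

### 3.4. The boundary condition

Equation (14) has an irregular singularity of rank one at infinity. In each closed half-plane $\pm\operatorname{Re}z\ge0$, for large $|z|$, it has a basis of solutions
$$
z^{-1}e^{icz}\big(1+O(1/z)\big),\qquad z^{-1}e^{-icz}\big(1+O(1/z)\big);
$$
see [O, Chapter 7, §2]. So in each half-plane
$$
\Phi(z)=z^{-1}(\alpha e^{icz}+\beta e^{-icz})+O(e^{c|y|}|z|^{-2}),\qquad(\alpha,\beta)\ne(0,0).
$$
Comparison on the two imaginary half-axes shows that the constants agree in the two half-planes. Since $\Phi$ is real, $\beta=\bar\alpha$. By (11), $\alpha=-i\beta$. Therefore, for some $b\ne0$,
$$
\Phi(z)=\frac bz\sin\Big(cz+\frac\pi4\Big)+O\big(e^{c|y|}|z|^{-2}\big),\qquad|z|\to\infty. \tag{15}
$$

Write $\mathcal Fh(z)=\int_{-1}^1h(t)e^{iczt}dt$. For $h\in C^2[-1,1]$, integration by parts gives
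$$
\mathcal Fh(z)=\frac{h(1)e^{icz}-h(-1)e^{-icz}}{icz}+O\big(e^{c|y|}|z|^{-2}\big). \tag{16}
$$
Let $h_0$ be the affine function with $h_0(\pm1)=\frac12bc\,e^{\pm i\pi/4}$. Then $\Phi-\mathcal Fh_0$ belongs to $B^1_c$. By the Paley–Wiener theorem it is the transform of a continuous function vanishing at $\pm1$. Hence $\Phi=\mathcal Fh$, where $h\in C[-1,1]$ and $h(1)=ih(-1)$.

Let $D_\mu$ be the differential operator in (1). Direct computation gives
$$
D_\mu e^{iczt}=\mathcal D_\mu e^{iczt}, \tag{17}
$$
where the operators act in $t$ and $z$ respectively. Taking the Fourier transform of (14) therefore gives $D_\mu h=\chi h$ on $(-1,1)$, in distributions and hence classically.

The points $t=\pm1$ are regular singular points with exponents $0,0$. At either point, the bounded solutions form a one-dimensional space, spanned by an analytic function that does not vanish there. Thus $h\in C^2[-1,1]$, and $\mu$ is admissible.

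## 4. Minimality and uniqueness

Let $0<\nu\le\mu$ be admissible, with solution $\tilde h$ and eigenvalue $\tilde\chi\in\mathbb C$. We show that $\nu=\mu$ and that $\tilde h$ is a multiple of $h$.

Put $A=\mathcal F\tilde h$ and $B(z)=A(-z)$. Because $1-t^2$ vanishes at the endpoints,
$$
\int_{-1}^1(D_\nu u)\,v=\int_{-1}^1u\,(D_\nu v)\qquad(u,v\in C^2[-1,1]). \tag{18}
$$
So (17) gives $\mathcal D_\nu A=\tilde\chi A$. By the computation (13),
$$
(z^2-1)(A'B-AB')-2\nu AB=W_0
$$
for some constant $W_0$. As noted above, $\tilde h(1)\ne0$. By (16), $A$ satisfies (15) with a nonzero constant in place of $b$.

Choose $y_0$ large. For $y\ge y_0$, both $|A|$ and $|B|$ are comparable to $e^{cy}/|z|$, and $iA/B\to1$ uniformly in $x$ as $y\to\infty$. In this half-plane
$$
\big(\log(iA/B)-\nu\ell\big)'=\frac{W_0}{(z^2-1)AB}=O(e^{-2cy}).
$$
Integrating along vertical rays gives $\log(iA/B)=\nu\ell+O(e^{-2cy})$. The same argument applied to $\Phi$ gives $\log N=\mu\ell+O(e^{-2cy})$. With $r=\nu/\mu\in(0,1]$, it follows that
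$$
N^r-iA/B=O(e^{-2cy})\qquad(y\ge y_0), \tag{19}
$$
uniformly in $x$. By (9), the principal power $N^r$ is analytic in the whole upper half-plane.

**The case $r<1$ is impossible.** By (19), the function $(N^rB-iA)B^\#$ is $O(|z|^{-2})$ for $y\ge y_0$. Its integral over the line $y=y_0$ is therefore zero.

The function $N$ is bounded on that line and has positive real part. The Schwarz–Pick lemma gives $|N(x+iy)|\le C/y$ for $0<y\le y_0$. The functions $A$, $B$ and $B'$ are $O(1/(1+|x|))$ in horizontal strips. We may thus move the contour to $y=\varepsilon>0$, and move the entire term $AB^\#$ down to the real axis:
$$
\int_{\mathbb R+i\varepsilon}N^rBB^\#\,dz=i\int_{\mathbb R}A(x)\overline{A(-x)}\,dx .
$$
The last integral is real, as the substitution $x\mapsto-x$ shows. So the left side has real part zero.

Now $B^\#(x+i\varepsilon)=\overline{B(x+i\varepsilon)}+O(\varepsilon/(1+|x|))$. Hence
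$$
\int_{\mathbb R}\operatorname{Re}\big(N(x+i\varepsilon)^r\big)\,|B(x+i\varepsilon)|^2\,dx=O(\varepsilon^{1-r}).
$$
By (9), $\operatorname{Re}N^r\ge\cos(\pi r/2)|N|^r$. Letting $\varepsilon\to0$, Fatou's lemma gives $\int_{\mathbb R}|\Phi/\Psi|^r|B|^2=0$. This is impossible, since $B\not\equiv0$.

**The case $r=1$.** By (19), the entire function $A\Psi-B\Phi$ is $O(|z|^{-2})$ for $y\ge y_0$. It is odd, so the same bound holds for $y\le-y_0$. In the remaining strip the bound follows from (15). By Liouville's theorem the function vanishes identically.

Therefore $A/\Phi=B/\Psi$ is entire. It is bounded, because (15) gives $|\Phi|+|\Psi|\ge C^{-1}e^{c|y|}/|z|$ for large $|z|$. So $A$ is a multiple of $\Phi$, and $\tilde\chi=\chi$.

Thus $1/(2\lambda)$ is the smallest admissible number, and its solution is unique up to a factor. Together with Theorem 2 and Lemma 5, this proves Theorem 1. ∎

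## 5. Proof of Corollary 4

A direct computation gives
$$
e^{-ict}(D_\mu-c^2)(e^{ict}t^k)=2ic(k+1-\mu)t^{k+1}+k(k+1)t^k-2ick\,t^{k-1}-k(k-1)t^{k-2}. \tag{20}
$$
If $\mu(c)=m$ is an integer, then $D_m$ preserves the space $V$ of functions $e^{ict}g(t)$ with $g$ a polynomial of degree less than $m$.

Suppose $\chi$ were not an eigenvalue of $D_m$ on $V$. Then $e^{ict}=(D_m-\chi)v$ for some $v\in V$. By (18),
$$
\Phi(1)=\int_{-1}^1h\,(D_m-\chi)v=0,
$$
which contradicts $\tau_1>1$. So $V$ contains an eigenfunction for $\chi$. The solutions bounded at $t=1$ form a one-dimensional space, and hence $h=e^{ict}g$ with $\deg g<m$.

On the line, $\lambda(s)$ increases strictly and continuously from $0$ to $1$. So exactly one $c$ satisfies $\lambda=\frac14$, that is, $\mu(c)=2$. Write $g=g_0+g_1t$. By (20), the vector $(-2icg_1,\ 2g_1-2icg_0)$ is a multiple of $(g_0,g_1)$. This says that $g_0g_1=ic(g_0^2-g_1^2)$, or equivalently
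$$
\frac{g(1)}{g(-1)}-\frac{g(-1)}{g(1)}=4ic .
$$
The boundary condition gives $g(1)/g(-1)=ie^{-2ic}$. Hence $\cos2c=2c$, and $s=4c/\sigma=2d/\sigma$. ∎

**Remark.** For $m=1$ we get $h=e^{ict}$ and $e^{2ic}=i$, so $c\ge\pi/4$. At $c=\pi/4$ the number $1$ is admissible, so $\lambda\ge\frac12$ there. Thus $\lambda(\pi/\sigma)=\frac12$, which recovers the half-mass threshold on the line studied in [MR].
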